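# Davenport's problem on value sets of polynomials: a proof of Müller's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1966 Davenport asked which polynomials $f,g\in\mathbb Q[X]$ have the same value set modulo almost every prime. We prove the answer conjectured by Müller. Up to linear substitutions, either $f=g$, or $f=h(D_8(X,A))$ and $g=h(D_8(\sqrt2X,A))$, where $D_8$ is the Dickson polynomial of degree 8. The same classification holds over every number field that meets $\mathbb Q^{\rm ab}$ only in $\mathbb Q$.

## 1. Introduction

For a polynomial $f$ over a number field and a prime $\mathfrak p$ at which $f$ is integral, let $V_{\mathfrak p}(f)$ be the set of values of $f$ on the residue field. Davenport asked for which $f,g\in\mathbb Q[X]$ one has $V_p(f)=V_p(g)$ for all but finitely many $p$. See [Fr12] for the history.

The obvious solutions are $g=f\circ\lambda$ with $\lambda$ linear. Another is $(X^8,16X^8)$. More generally, define the Dickson polynomials by
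$$D_n(z+A/z,A)=z^n+(A/z)^n .$$
Müller found that $D_8(X,A)$ and $D_8(\sqrt2X,A)$ have the same value sets. He conjectured that these pairs, composed on the left with an arbitrary polynomial, give all the non-obvious solutions ([Mü98, Conj. 11.3], in the amended form [Fr12, Conj. 7.26]).

The best previous results known to me are the following.

* Fried [Fr73] showed that only the obvious solutions exist when $f$ is indecomposable.
* Müller [Mü98] extended this to compositions of two indecomposables. See also Müller–Völklein [MV].
* Rosenberg treated the case where no right composition factor of $f$ is linearly related to a power or a Chebyshev polynomial (see [KNR, §1]).
* Equality of value sets forces $f(X)-g(Y)$ to be reducible when $\deg f>1$. Behajaina, König and Neftin [BKN1] recently classified the reducible $f(X)-g(Y)$, solving the Davenport–Lewis–Schinzel problem. Their theorem constrains the leftmost composition factors of $f$ and $g$, whereas Davenport's problem concerns all the factors.

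We prove the conjecture, with no restriction on the number or type of composition factors.

**Theorem 1.** *Let $k_0$ be a number field with $k_0\cap\mathbb Q^{\rm ab}=\mathbb Q$, for example $k_0=\mathbb Q$. Let $f,g\in k_0[X]$ be nonconstant. Then $V_{\mathfrak p}(f)=V_{\mathfrak p}(g)$ for all but finitely many $\mathfrak p$ if and only if one of the following holds.*

1. *$g=f\circ\lambda$ for a linear $\lambda\in k_0[X]$.*
2. *There are linear $\lambda,\lambda'\in k_0[X]$, a polynomial $h\in k_0[X]$ and $A\in k_0$ with*
$$f\circ\lambda=h(D_8(X,A)),\qquad g\circ\lambda'=h(D_8(\sqrt2X,A)).$$

**Corollary 2.** *Suppose $f,g\in k_0[X]$ are nonconstant and have the same value sets modulo almost all primes. Then the Galois actions on the roots of $f(X)-t$ and of $g(X)-t$ have the same permutation character. If $f$ and $g$ are monic, then $g(X)=f(\pm X+c)$ with $c\in k_0$.*

Some hypothesis on $k_0$ is needed. There are further pairs of degree 7 over $\mathbb Q(\sqrt{-7})$, and an infinite series of further pairs over other number fields [Mü97].

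**Method.** By induction on the degree, $f$ and $g$ differ only in their rightmost factor. The decomposition group at infinity supplies Galois elements whose fixed points are known exactly. We multiply these by elements of a block kernel. Equality of value sets then forces the kernel measuring the difference between $f$ and $g$ to be constant on blocks, and we show that this happens only in the expected cases.

The use of the decomposition group at infinity goes back to Fried [Fr73]. The view of block kernels as cyclic codes, and the emphasis on kernels that are constant on blocks, come from [BKN1, BKN2], but we use no theorem of those papers. The classification of finite simple groups enters only through (F3) below. No computer calculation is used.

## 2. Set-up

Throughout, $k$ is $k_0$ or $k_0(\sqrt2)$. Its only roots of unity are $\pm1$. Let $\Pi$ be the absolute Galois group of $k(t)$, and $\Pi_0\le\Pi$ that of $\bar k(t)$. By the *roots of $f$* we mean the roots of $f(X)-t$. We write $\operatorname{Mon}(f)$ for the group that $\Pi_0$ induces on them.

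We write $G$ and $G_0$ for the finite groups induced by $\Pi$ and $\Pi_0$ on the roots of the polynomials under discussion. For a finite group $N$, we write $N'$ and $N''$ for the first two derived subgroups, and $N^\infty$ for the last term of the derived series.

Polynomials $f,g$ are *Kronecker conjugate over $k$* if an element of $\Pi$ fixes a root of $f$ exactly when it fixes a root of $g$. By a criterion of Fried, this is equivalent to $V_{\mathfrak p}(f)=V_{\mathfrak p}(g)$ for almost all $\mathfrak p$ (see [Mü97, Mü98]).

### 2.1. Numbering the roots

Embed $\overline{k(t)}$ in the field of Puiseux series in $1/t$. Let $\sigma\in\Pi_0$ act by $t^{1/n}\mapsto\zeta_nt^{1/n}$, where $\zeta_n=e^{2\pi i/n}$.

The group $\operatorname{Gal}(\bar k/k)$ acts on the coefficients. Let $\tau_a\in\Pi$ be such an automorphism with cyclotomic character $a=(a_\ell)\in\prod_\ell\mathbb Z_\ell^\times$. Every $a$ occurs for $k=k_0$, and every $a$ with $a_2\equiv\pm1\pmod 8$ occurs for $k=k_0(\sqrt2)$.

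**Convention.** Components of $a$ that we do not specify are $-1$. We put $\iota=\tau_{-1}$.

If $f\in k[X]$ is monic of degree $n$, there is a unique $x(T)=T+\cdots\in k((1/T))$ with $f(x(T))=T^n$. The roots of $f$ are $x_j=x(\zeta_n^jt^{1/n})$ for $j\in\mathbb Z/n$, and on indices
$$\sigma(j)=j+1,\qquad \tau_a(j)=aj .$$

### 2.2. Decompositions

We decompose monic polynomials into monic factors. Suppose $f=h\circ P$ and $m=\deg h$. Then $P(x_j)$ is the root $u_j$ of $h$ with index $j \bmod m$. The residue classes modulo $m$ are the *$P$-blocks*. The *kernel* of the decomposition is the subgroup of $G_0$ fixing every $u_j$. It contains $\sigma^m$.

Conversely, a $G_0$-invariant equivalence relation on $\mathbb Z/n$ is $\sigma$-invariant, so it is a congruence modulo some $m$. It is then invariant under all $\tau_a$, hence under $G$. By Lüroth's theorem it comes from a decomposition over $k$.

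An indecomposable right factor is called *minimal*. Distinct minimal right factors have coprime degrees. A polynomial of degree $n$ is *centred* if its coefficient of $X^{n-1}$ is zero. Nonlinear right factors of a centred polynomial are centred. In particular, a centred polynomial has a quadratic right factor if and only if it is even.

The next lemma is standard (cf. [Mü98]).

**Lemma 2.1.** *Kronecker conjugate polynomials $f,g$ have the same degree and the same splitting field. If $f=h\circ P$, then $g=\tilde h\circ\tilde P$ with $h$ and $\tilde h$ Kronecker conjugate.*

*Proof.* The element $\sigma^i$ fixes a root of $f$ exactly when $\deg f\mid i$, so the degrees agree.

Let $N$ be normal in $G$. Its orbits define left factors $f_N$ of $f$ and $g_N$ of $g$. An element $\gamma$ fixes an $N$-orbit exactly when some element of $\gamma N$ has a fixed point. Hence $f_N$ and $g_N$ are Kronecker conjugate. Take for $N$ the kernel of $G$ on the roots of $h$, so that $f_N=h$. The case $h=f$, together with symmetry, shows that the splitting fields agree. ∎

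### 2.3. Known facts

**(F1)** A monic centred polynomial of degree $d\ge3$ over $k$ has cyclic or dihedral monodromy if and only if it is $D_d(X,A)+c$ with $A,c\in k$. The group is cyclic exactly when $A=0$. (See [ZM, §3].)

**(F2)** Of two distinct minimal right factors of a polynomial, at least one has cyclic or dihedral monodromy. This follows from Ritt's second theorem [Ri, ZM].

**(F3)** (Müller [Mü95].) If $Q\in k_0[X]$ is indecomposable of degree $d$, then $\operatorname{Mon}(Q)$ is one of the following:

* cyclic or dihedral, with $d$ prime;
* $S_4$, with $d=4$;
* $A_d$ ($d$ odd) or $S_d$ with $d\geq5$, or $\mathrm{PGL}_2(5)$, $\mathrm{P\Gamma L}_2(8)$, $\mathrm{P\Gamma L}_2(9)$ with $d=6,9,10$.

Müller's list over $\mathbb C$ contains nine more groups. They are excluded over $k_0$ just as over $\mathbb Q$: in their normalizers in $S_d$, a $d$-cycle is not conjugate to all of its powers of order $d$, contrary to §2.1.

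We call $Q$ *cyclic*, *dihedral*, *quartic* or *nonsolvable* accordingly. A polynomial over $k$ is *admissible* if every indecomposable factor in each of its decompositions has its group in this list. If $f\in k_0[X]$ and $c\in k^\times$, then $f(cX)$ is admissible. **From now on all polynomials whose roots we consider are admissible.**

Let $Q$ be quartic or nonsolvable, and let $S$ be the socle of $\operatorname{Mon}(Q)$. We need two consequences of the list.

**(F4)** Suppose a group acts on two sets of size $d$ with the same kernel, and induces on each a normal subgroup of a quartic or nonsolvable group from (F3). If some element is a $d$-cycle on both sets, then the actions are equivalent.

Indeed, in the projective cases a point stabilizer is the normalizer of a Sylow subgroup of the socle. In the other cases all automorphisms are induced by $S_d$, except for the outer automorphisms of $S_6$, which do not preserve 6-cycles.

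**(F5)** If $Q$ is nonsolvable, then $S$ is simple and 2-transitive. On any coset of $S$ in $S_d$, the number of fixed points therefore has mean 1 and mean square 2. So every coset contains a derangement.

If $N\le\operatorname{Mon}(h\circ Q)$ is the kernel of the decomposition, then $N^\infty$ is a subdirect power of $S$, hence a direct product of copies of $S$. Exactly one copy acts nontrivially on a given block, and its centralizer in $N$ is the kernel of $N$ on that block.

### 2.4. Reduction to two theorems

**Theorem A.** *Let $f,g$ be monic, centred, admissible and Kronecker conjugate over $k_0(\sqrt2)$. Then $g(X)=f(\pm X)$.*

**Theorem B.** *Let $f\in k[X]$ be monic, even, nonconstant and admissible.*

1. *If $k=k_0(\sqrt2)$ and $f(X)$ is Kronecker conjugate to $f(\sqrt{-1}\,X)$, then $f\in k[X^4]$.*
2. *If $k=k_0$ and $f(X)$ is Kronecker conjugate to $f(\sqrt2X)$, then $f=h(D_8(X,A))$ with $h\in k[X]$ and $A\in k$.*

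*Proof of Theorem 1 and Corollary 2.* We first check that the pairs in (2) are solutions. The roots of $D_8(X,A)$ have the form $x_j=\zeta_8^jz+A/(\zeta_8^jz)$. An element of $\Pi$ with cyclotomic character $a$ acts on them by a map $j\mapsto\pm aj+b$. It acts on the roots $x_j/\sqrt2$ of $D_8(\sqrt2X,A)$ by the same map if $a\equiv\pm1\pmod 8$, and by $j\mapsto\pm aj+b+4$ otherwise. In the second case $\gcd(\pm a-1,8)$ divides 4, so the two maps have equally many fixed points. Thus the permutation characters agree. Composing with $h$ induces both characters, so they still agree.

Conversely, let $f,g$ be Kronecker conjugate over $k_0$, of degree $n$. We may assume that both are centred and $f$ is monic. Let $b$ be the leading coefficient of $g$. Every element of $\operatorname{Gal}(\bar k_0/k_0)$ fixes $x_0$. It therefore fixes a root of $g$, and hence an $n$-th root of $b$. So $b$ is an $n$-th power in almost all completions of $k_0$.

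By the Grunwald–Wang theorem [AT, Ch. X], either $b\in k_0^{\times n}$, or $8\mid n$ and $b\in2^{n/2}k_0^{\times n}$. Thus $b=c^n$ with $c\in k_0^\times\cup\sqrt2\,k_0^\times$. Theorem A, applied to $f$ and $g(X/c)$, gives $g(X)=f(\pm cX)$.

If $c\in k_0$, we are in case (1). Otherwise we rescale over $k_0$ to get $g(X)=f(\sqrt2X)$. Then $f$ is even, and Theorem B gives case (2). If $f$ and $g$ are both monic, we may take $c=1$. ∎

## 3. Three lemmas

**Lemma 3.1.** *Let $\delta=(U-c)^2-4A$ with $A\ne0$, and let $L$ be monic of degree $l$. Suppose $\delta\cdot(\delta_1\circ L)$ is a square in $\bar k[U]$, where $\delta_1$ is monic, squarefree and of even degree. Then $L=D_l(U-c,A)+c_1$ and $\delta_1(W)=(W-c_1)^2-4A^l$ for some $c_1$.*

*Proof.* Let $\deg\delta_1=2r>0$. Since $\deg L'=l-1$, the polynomial $\delta_1\circ L$ has at least $2rl-2(l-1)$ simple zeros. So $r=1$, and $(L-c_1)^2-\delta R^2$ is a nonzero constant for some $c_1$ and some monic $R$.

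Put $U-c=z+A/z$. Then $L-c_1+(z-A/z)R$ is a unit of $\bar k[z,1/z]$, so it equals $2z^l$. Substituting $A/z$ for $z$ gives $L-c_1-(z-A/z)R=2(A/z)^l$. Add and multiply these two identities. ∎

The next lemma is close to [KNR, §3].

**Lemma 3.2.** *Let $f=h\circ Q$ have degree $n=md$, where $Q$ is quartic or nonsolvable of degree $d$, with socle $S$. Let $N\le\operatorname{Mon}(f)$ be the kernel. Call two $Q$-blocks* linked *if $N$ has the same kernel on them.*

*(a) On the union of two blocks that are not linked, $N$ induces a group containing $S\times S$.*

*(b) The classes of roots with equal stabilizers in $N$ are the blocks of a right factor whose degree $e$ is prime to $d$. The $Q$-blocks $j,j'\in\mathbb Z/m$ are linked exactly when $j\equiv j'\pmod{m/e}$. The element $\sigma^{n/e}$ centralizes $N$.*

*Proof.* (a) The two kernels have the same index, so neither contains the other. Each therefore induces a nontrivial normal subgroup on the other block, and this contains $S$.

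(b) Equality of stabilizers is an invariant equivalence relation. Since $N$ is 2-transitive on each $Q$-block, a class meets a $Q$-block at most once. Hence $\gcd(e,d)=1$. By (F4), two blocks are linked exactly when some class meets both. For $\nu\in N$, the roots $\nu\sigma^{n/e}x_j$ and $\sigma^{n/e}\nu x_j$ lie in the same class and the same $Q$-block, so they are equal. ∎

**Standing notation.** Let $h$ be monic of degree $m$, with roots $u_j$, and let $Q$ be a minimal right factor of $h$, of degree $d$. Then:

* $B\subset\mathbb Z/m$ is the $Q$-block containing 0, and $\rho=\sigma^{m/d}$;
* $N$ is the subgroup of $G_0$ preserving every $Q$-block;
* $H$ is the stabilizer of $u_0$ in $G_0$.

Let $l$ be a power of a prime $p$, and let $r\in k(U)^\times$. Suppose $G_0$ also acts on the $l$-th roots $z_j$ of the $r(u_j)$. Let $\psi:H\to\mathbb Z/l$ be the Kummer character of $z_0$.

We say that $\psi$ *descends* if it vanishes on $M\cap H$ for some normal subgroup $M$ of $G_0$ whose orbits on $\mathbb Z/m$ are the $Q$-blocks. In that case $\psi$ extends to a character of $MH$ that is trivial on $M$. Since $MH$ is the stabilizer of $Q(u_0)$, Kummer theory gives
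$$r\equiv r_1\circ Q\pmod{\bar k(U)^{\times l}}\quad\text{for some rational function } r_1. \tag{3.1}$$
If the extension vanishes on $\rho$, then the order of $r_1$ at infinity is divisible by $l$.

**Lemma 3.3.** *Let $\Gamma$ be the Galois group over $\bar k(t)$ of the field generated by all $u_j$ and $z_j$. Let $K\subset(\mathbb Z/l)^m$ be the subgroup fixing all $u_j$. Suppose every element of $K$ is constant on each $Q$-block.*

*(a) If $p\nmid d$, or if $p$ is odd and $Q$ is nonsolvable, then $\psi$ descends.*

*(b) If $l=2$ and $r=U-\alpha$, then $Q$ is not nonsolvable of even degree.*

*Proof.* We may take $G_0=\Gamma$. The hypothesis says that $K$ is central in $N$.

Suppose $Q$ is solvable and $d$ is a power of a prime $q\neq p$. The elements of $N/K$ that act on every block through the socle form a nontrivial $q$-group, normal in $\Gamma/K$. By primitivity it is transitive on each block. Its preimage in $N$ is $K\times M$ with $M$ a $q$-group, and $\psi$ vanishes on $M\cap H$.

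Now let $Q$ be nonsolvable, and put $M=N^\infty$. By (F5), $M$ is a central product of quasisimple groups. So the group $\hat S$ of monomial matrices that $M$ induces on $(z_j)_{j\in B}$ is a perfect central extension of $S$. Its centre consists of scalar matrices. We examine $\psi$ on the stabilizer $\hat S_0$ of $0\in B$.

An automorphism of a perfect group that is trivial modulo the centre is trivial. Hence:

$(*)$ An element of $\Pi$ that fixes $B$ pointwise centralizes $\hat S$.

If $S=A_d$ with $d\ge7$, then $\hat S_0$ is perfect, because the nontrivial covers of $A_d$ remain nonsplit over $A_{d-1}$. So $\psi(\hat S_0)=0$. This proves (a) for these groups. It also proves (b) for them, since (3.1) is impossible when $l=2$, $r=U-\alpha$ and $d$ is even.

In the remaining cases $d\in\{5,6,9,10\}$.

* *Let $p$ be odd.* Then $\iota$ acts on $B$ like some $\gamma\in\Pi_0$. Indeed, $\iota$ is even when $d=5$, and in the other cases $\operatorname{Mon}(Q)$ is self-normalizing in $S_d$. By $(*)$, $\gamma^{-1}\iota$ centralizes $\hat S$. It inverts the roots of unity, so $\psi=-\psi$ on $\hat S_0$.
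* *Let $p=2$ and $d\in\{5,9\}$.* The centre of $\hat S$ has determinant 1, so it is trivial. Then $\hat S_0$ is $A_4$ or $2^3{:}7$, and has no subgroup of index 2.
* *Let $l=2$, $r=U-\alpha$ and $d\in\{6,10\}$.* Take $a_3=a_5=1$, so that $a\equiv1+d\pmod{2d}$. Then $\tau_a$ fixes $B$ pointwise and acts on the $z_j$, $j\in B$, with alternating signs. This contradicts $(*)$. ∎

## 4. Right factors of odd prime degree

**Proposition 4.1.** *Let $f=h\circ P$ and $g=h\circ\tilde P$ be centred and Kronecker conjugate over $k$, with $h,P,\tilde P$ monic. Suppose $P$ is cyclic or dihedral of odd prime degree $p$. Then $g(X)=f(\pm X)$.*

### 4.1. A rigidity lemma for cyclic codes

Consider functions $\mathbb Z/p^e\to\mathbb F_p$, and put $\Delta\varphi(j)=\varphi(j+1)-\varphi(j)$. The translation-invariant subspaces are the spaces $W_r=\ker\Delta^r$. The space $W_r$ is spanned by the functions $\binom ji$ with $i<r$. If $q\mid p^e$, then $W_q$ consists of all functions of period $q$. Call a function *zero-free* if it vanishes nowhere.

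**Lemma 4.2.** *Let $\theta=1+\eta$ be a unipotent automorphism of $W_r$. Suppose it commutes with translations and with $j\mapsto-j$, and sends zero-free functions to zero-free functions. Then $\eta^2=0$. If $\eta\ne0$, then $e\ge2$ and every $\eta\varphi$ has period $p^{e-1}$.*

*Proof.* First observe:
$$\text{if $\varphi$ is zero-free and $\eta^2\varphi=0$, then $\eta\varphi=0$.}\tag{4.1}$$
This holds because $\theta^c\varphi=\varphi+c\,\eta\varphi$ is zero-free for every $c\geq0$.

Assume $\eta\neq0$. Then $\eta$ is $\Delta^i$ times a unit of $\mathbb F_p[\Delta]/(\Delta^r)$, with $0<i<r$. Negation conjugates $\Delta$ to $-\Delta(1+\Delta)^{-1}$, so $i$ is even. Let $q$ be the power of $p$ with $q<r\le pq$.

Since $p$ is odd, a linear form on $\mathbb F_p^q$ with at least two nonzero coefficients vanishes on some zero-free vector. So $\theta$ acts on $W_q\cong\mathbb F_p^q$ by a monomial matrix, which must be a multiple of a translation. This matrix is unipotent and commutes with negation, so it is the identity. Thus $i\ge q$, and $i>q$ by parity.

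Suppose $r>2q$. Put $b=\max(i,2q)<r$. The function $\binom jb$ has period $pq$ and vanishes for $0\le j<2q$. So it omits a value on each residue class modulo $q$. Adding an element of $W_q$, we obtain a zero-free function $\varphi$. Since $0\le b-i<q$, we have $0\ne\eta\varphi\in W_q$. This contradicts (4.1).

Hence $q<i<r\le2q$. It follows that $q>1$, that $\eta W_r\subset W_q$, and that $\eta^2=0$. ∎

### 4.2. Comparing the two kernels

Assume the hypotheses of Proposition 4.1. Let $x_j,y_j,u_j$ be the roots of $f,g,h$. Put $m=\deg h$ and $s=\sigma^m$.

By Lemma 2.1, the two decompositions have the same kernel, and it acts faithfully on both sets of roots. It is solvable, so $\tilde P$ is also cyclic or dihedral. Let $V$ be the normal Sylow $p$-subgroup of the kernel. An element $\kappa\in V$ acts by
$$x_j\mapsto x_{j+m\varphi(j)},\qquad y_j\mapsto y_{j+m\tilde\varphi(j)},$$
with *phase functions* $\varphi,\tilde\varphi:\mathbb Z/m\to\mathbb F_p$.

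Isomorphic submodules of $\mathbb F_p[\mathbb Z/m]$ are equal. So $\varphi$ and $\tilde\varphi$ range over the same space $\mathcal V$, and $\varphi\mapsto\tilde\varphi$ is an automorphism $\theta$ of $\mathcal V$. It fixes the constants, which come from $s$. Conjugating by $\sigma$ and $\iota$ shows that it commutes with translations and negation.

Let $\mathcal V^\pm$ be the eigenspaces of translation by $m/2$. If $m$ is odd, put $\mathcal V^+=\mathcal V$ and $\mathcal V^-=0$.

Let $p^e$ be the $p$-part of $m$, and let $E\le\mathbb Z/m$ be the subgroup of order $p^e\gcd(2,m)$. In this section $\tau=\tau_a$ with $a_p=1$. Its fixed set on $\mathbb Z/m$ is $E$, and it fixes all $x_j$ and $y_j$ lying over $E$.

**Lemma 4.3.** *There is an $\omega$, equal to the identity or to translation by $m/2$, such that $\eta=\omega\theta-1$ has the following properties.*

*(a) $\eta^2=0$, and $\eta$ kills every zero-free function in $\mathcal V$.*

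*(b) Either $\eta=0$, or $p\mid m$ and all functions in $\eta\mathcal V$ have period $m/p$.*

*(c) If $p\mid m$ and some function in $\mathcal V^+$ does not have period $m/p$, then $\eta=0$.*

*Proof.* Kronecker conjugacy on the coset $\tau V$ says that $\varphi$ has a zero on $E$ exactly when $\theta\varphi$ has one. Adding constants, we see that $\varphi(E)=(\theta\varphi)(E)$. So $\theta$ induces an automorphism of $\mathcal V|_E$ that preserves sets of values.

Restriction to the subgroup of order $p^e$ identifies each of $\mathcal V^\pm|_E$ with some $W_r$, and respects zero-freeness. On each of them $\theta$ is a scalar times a unipotent map. The scalar is 1 on $\mathcal V^+|_E$. It is $\pm1$ on $\mathcal V^-|_E$, as one sees from the function equal to $1$ and $-1$ on the two cosets of that subgroup. Choose $\omega$ to cancel this sign.

Lemma 4.2 and the argument of (4.1) now give (a) and (b) after restriction to $E$. Applying this to all translates gives them on $\mathbb Z/m$.

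For (c), let $\tau'=\tau_a$ with $a_p=1+p$. Its fixed set on $\mathbb Z/m$ is the subgroup $E_1$ of order $p\gcd(2,m)$. Over $E_1$ it acts with a phase function that is a homomorphism $E_1\to\mathbb F_p$. By hypothesis $\mathcal V^+|_{E_1}$ contains $W_2$, so it contains this homomorphism. Hence some $\tau''\in\tau'V$ fixes all $x_j$ over $E_1$.

The element $\tau''$ also fixes all $y_j$ over $E_1$. Otherwise some $\tau''s^c$ with $p\nmid c$ would fix a root of $g$ and no root of $f$. Repeat the argument above with $\tau''$ and $E_1$. Lemma 4.2 with $e=1$ shows that $\theta$ is the identity or translation by $m/2$. As $\omega\theta$ is unipotent, $\eta=0$. ∎

### 4.3. The dihedral case

For $\gamma\in G_0$, let $\epsilon_\gamma$ be the phase function of $\gamma^{-1}s\gamma$ on the roots of $f$. It is zero-free, and
$$\epsilon_\sigma=1,\qquad\epsilon_{\gamma\gamma'}(j)=\epsilon_\gamma(\gamma'j)\,\epsilon_{\gamma'}(j).\tag{4.2}$$
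Write $P=D_p(X,A)+c$. On the stabilizer of $u_0$, the map $\gamma\mapsto\epsilon_\gamma(0)$ is the quadratic character of $\sqrt{(u_0-c)^2-4A^p}$. Thus every $\epsilon_\gamma$ takes values in $\{\pm1\}$, and all of them equal 1 exactly when $P$ is cyclic.

The next lemma involves only $f$. It applies to any monic polynomial with a dihedral right factor.

**Lemma 4.4.** *Let $A\ne0$. Write $j\approx j'$ if $\epsilon_\gamma(j)=\epsilon_\gamma(j')$ for all $\gamma\in G_0$. The classes are the blocks of a decomposition $h=h_0\circ L$, and $L\circ P=D_{lp}(X,A)+c_1$, where $l=\deg L$. On the stabilizer of $w=L(u_0)$, the map $\gamma\mapsto\epsilon_\gamma(0)$ is the character of $\sqrt{(w-c_1)^2-4A^{lp}}$.*

*Proof.* By (4.2), the relation is $G_0$-invariant, and $\epsilon_\gamma(0)$ is a character of the stabilizer of $w$. This character is trivial on powers of $\sigma$, so it is unramified at infinity. Apply Lemma 3.1. ∎

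Define $\tilde\epsilon_\gamma$ in the same way for $g$. Then $\tilde\epsilon_\gamma=\theta\epsilon_\gamma=\omega\epsilon_\gamma$ by Lemma 4.3(a). In particular, $P$ is dihedral exactly when $\tilde P$ is, and both give the same relation $\approx$.

*Proof of Proposition 4.1 for dihedral $P$.* If $\tilde\epsilon=\epsilon$, then $P$ and $\tilde P$ have the same $c$ and the same $A^p$. Hence $P=\tilde P$.

Otherwise $\tilde\epsilon_\gamma(j)=\epsilon_\gamma(j+m/2)$ and $l$ is odd. Comparing (4.2) for $\epsilon$ and $\tilde\epsilon$ gives $\gamma(j+m/2)\approx\gamma(j)+m/2$ for all $\gamma\in G_0$. So $h_0$ has a quadratic right factor. After a translation, $h_0$ is even and $L(u_{m/2})=-L(u_0)$.

Comparing the characters in Lemma 4.4, and using that $lp$ is odd, we get
$$L\circ\tilde P=D_{lp}(X,A)-c_1=-(L\circ P)(-X).$$
Hence $g(X)=f(-X)$. ∎

### 4.4. The cyclic case

Now $P=X^p+\alpha$ and $\tilde P=X^p+\beta$. We use §3 with $l=p$, $r=(U-\beta)/(U-\alpha)$ and $z_j=y_j/x_j$. The group $K$ of Lemma 3.3 is then $(\theta-1)\mathcal V$.

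**Step 1: $h(\alpha)=h(\beta)$, and $h$ has equal ramification indices $e_\alpha=e_\beta$ at these points.**

Let $\gamma$ generate an inertia group over $t=h(\alpha)$. Each cycle of $\gamma$ on the $u_j$ lifts to $p$ cycles of the same length on the $x_j$, except that the cycle belonging to $\alpha$ lifts to a single cycle. The same holds for the $y_j$, with $\beta$ in place of $\alpha$.

So $\gamma^{e_\alpha}s^c$ fixes some $x_j$ for some $c$ prime to $p$. It then fixes some $y_j$, which forces $h(\beta)=h(\alpha)$ and $e_\beta\mid e_\alpha$. Symmetry gives equality. In particular, we may assume $m>1$.

**Step 2: after possibly replacing $g(X)$ by $g(-X)$, the group $K$ is constant on the blocks of some minimal right factor $Q$ of $h$.**

Since $s$ is central in $G_0$, this group acts on both kinds of phase function by permuting coordinates. So $\theta$ is $G_0$-equivariant.

If $\mathcal V$ does not separate the points of $\mathbb Z/m$, choose $Q$ so that $\mathcal V$ itself is constant on $Q$-blocks.

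Suppose $\mathcal V$ separates points. If $\omega\ne1$, then $\omega=\theta^p$ is $G_0$-equivariant, so $j\mapsto j+m/2$ commutes with $G_0$. After a translation, $h$ is then even. Replacing $g(X)$ by $g(-X)=h(X^p-\beta)$ replaces $\theta$ by $\omega\theta$. So we may assume $\omega=1$. Then $K=\eta\mathcal V$ does not separate points, by Lemma 4.3(b), and $Q$ exists.

Assume from now on that $\alpha\ne\beta$. We derive a contradiction.

**Step 3: $\psi$ does not descend, for any minimal right factor $Q$ of $h$.**

Suppose (3.1) holds. If $Q(\alpha)=Q(\beta)$, then by Step 1 the function $r_1\circ Q$ has the same order at $\alpha$ and $\beta$. This gives $-1\equiv1\pmod p$, which is false.

If $Q(\alpha)\neq Q(\beta)$, then all points other than $\alpha,\beta$ in these two fibres of $Q$ have multiplicity divisible by $p$. The two fibres then contain at most $2+2(d-1)/p<d+1$ points. But any two fibres of a polynomial of degree $d$ contain at least $d+1$ points.

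By Steps 2 and 3 and Lemma 3.3(a), the factor $Q$ from Step 2 is cyclic or dihedral of degree $p$.

**Step 4: $Q$ is not cyclic.**

Otherwise translate so that $Q=U^p+\text{const}$. Then $\rho$ is central in $\operatorname{Mon}(h)$, and $H$ fixes $B$ pointwise. For $\gamma\in H$, the image of $[\gamma,\rho]$ in $\Gamma$ lies in $K$, so it is constant on $B$. Therefore $H$ fixes $z_0z_{2m/p}/z_{m/p}^2$. This means that
$$r(U)\,r(\zeta_p^2U)/r(\zeta_pU)^2$$
is a $p$-th power. One of $\alpha,\beta$ is nonzero. Since $\zeta_p\notin k$, the displayed function has order $\pm1$ at that point, a contradiction.

**Step 5: $Q$ is not dihedral.**

Suppose it is. Let $\Lambda$ be the normal closure of $\rho=\sigma^{m/p}$ in $G_0$. Each element of $\Lambda$ acts on each $Q$-block of $\mathbb Z/m$ as a power of $\rho$. In this step, let $\epsilon_\gamma(j)=\pm1$ be the exponent with which $\gamma^{-1}\rho\gamma$ acts on the $Q$-block containing $j$. These are the functions of §4.3 for the right factor $Q$ of $h$.

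Choose one $x_j$ over each point of a $Q$-block. Their product is a $p$-th root of $Q(u_j)-Q(\alpha)$. The element $\rho$ multiplies every such $p$-th root by $\zeta_p$, and hence so does each conjugate of $\rho$. We obtain a homomorphism $\mathrm n:\Lambda\to\mathbb F_p$, equal to 1 on the conjugates of $\rho$, with this property:

$(\dagger)$ If $\nu\in\Lambda$ fixes a $Q$-block pointwise, then its $x$-phases on that block have sum $\mathrm n(\nu)$.

*First we show that $\mathcal V$ is large.* Put $\nabla\varphi(j)=\varphi(j+m/p)-\varphi(j)$, and let $\nu=\gamma^{-1}\rho\gamma$. Over a given $Q$-block, write $\nu=\rho^{\epsilon_\gamma}\delta$, where $\delta$ fixes the block pointwise. By $(\dagger)$ the phases of $\delta$ have sum $1-\epsilon_\gamma$. The commutator $\nu^{-1}\rho^{-1}\nu\rho$ lies in $V$ and has phase function $\nabla\delta$ on this block. The operator $\nabla^{p-1}$ is summation over the block, and $p\ge3$. Hence
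$$1-\epsilon_\gamma\in\nabla^{p-2}\mathcal V\subset\nabla\mathcal V\qquad(\gamma\in G_0).\tag{4.3}$$

If $\epsilon_\gamma$ takes the value $-1$, then the component of $1-\epsilon_\gamma$ in $\mathcal V^+$ takes the value 1 or 2. So $\nabla\mathcal V^+\ne0$. By the choice of $Q$ in Step 2, $\mathcal V$ separates points and $\omega=1$. Lemma 4.3(c) now gives $\theta=1$, so $K=0$.

By Lemma 3.3(a) and Step 3, $h$ then has no quadratic right factor. If $m$ is even, Lemma 4.4 shows that some $\epsilon_\gamma$ is not invariant under translation by $m/2$. So $\nabla\mathcal V^-\ne0$ by (4.3). For either parity of $m$, the description of the spaces $W_r$ now gives:

$(\ddagger)$ $\mathcal V|_E$ contains every function on $E$ that is constant on $Q$-blocks.

*Now we show that $\psi$ descends.* Let $\nu\in\Lambda\cap H$ with $\mathrm n(\nu)\neq0$. Since $K=0$, we have $\Gamma=\operatorname{Mon}(h)$, and in this group $\nu$ commutes with $\rho$. So on $B$ the $y$-phases of $\nu$ are its $x$-phases plus the constant $\psi(\nu)$.

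The fixed set of $\tau\nu$ on $\mathbb Z/m$ is a union of $Q$-blocks inside $E$, including $B$. On each of them the $x$-phases have nonzero sum, so they omit a value. Let $Z\subsetneq\mathbb F_p$ be the set of $x$-phases on $B$.

Take any $c\notin Z$. By $(\ddagger)$ there is a $\kappa\in V$, with phase $-c$ on $B$, such that $\tau\nu\kappa$ fixes no $x_j$. Then it fixes no $y_j$, so $c\notin Z+\psi(\nu)$. Thus $Z+\psi(\nu)\subset Z$, which forces $\psi(\nu)=0$.

Such elements $\nu$ exist: take $\rho\gamma^{-1}\rho\gamma$ with $\epsilon_\gamma(0)=-1$. They form the complement of a proper subgroup of $\Lambda\cap H$, so they generate $\Lambda\cap H$. Hence $\psi$ descends, contradicting Step 3. This proves Proposition 4.1. ∎

## 5. Quadratic right factors

In this section $\tau$ is either $\iota$ or, if $k=k_0$, the element $\tau_a$ with $a_2=3$. Let $h\in k[X]$ be monic of degree $m$. The fixed points of $\tau$ on $\mathbb Z/m$ are $0$ and, if $m$ is even, $m/2$.

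For $\delta\in k$ and $\gamma\in\Pi$ fixing $u_j$, define the *sign* $\chi_\delta(\gamma,j)\in\mathbb F_2$ to be 0 if $\gamma$ fixes $\sqrt{u_j-\delta}$, and 1 otherwise. Then
$$\chi_\delta(\tau,0)=0,\qquad\chi_\delta(\tau,m/2)=1.$$
Multiplying by $s=\sigma^m$ changes all signs.

Fix $\alpha\ne\beta$ in $k$, and let $G$ act on the roots of both $h(X^2+\alpha)$ and $h(X^2+\beta)$. For $\gamma$ fixing $u_0$, put
$$\psi(\gamma)=\chi_\alpha(\gamma,0)+\chi_\beta(\gamma,0).$$
This is the Kummer character for $r=(U-\alpha)(U-\beta)$, and $\psi(\tau)=\psi(s)=0$.

Call a right factor of $h$ *adapted* if it has degree $d>1$ and equals
$$D_d\Big(U-\frac{\alpha+\beta}2,\ \frac{(\alpha-\beta)^2}{16}\Big)+\text{const}.$$
By (3.1) and Lemma 3.1:
$$\text{if $\psi$ descends and its extension vanishes on $\rho$, then $Q$ is adapted.}\tag{5.1}$$

**Lemma 5.1.** *Let $h$ be even and let $\delta,\delta'\in k$. If $(u_0-\delta)(u_0-\delta')$ is a square in $\bar k(u_0,\dots,u_{m-1})$, then $\delta'=\pm\delta$.*

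*Proof.* The element $\sigma^{m/2}$ negates every $u_j$. It is central in $\operatorname{Mon}(h)$, so it preserves the field generated over $\bar k(u_0)$ by the square root. If $\delta\neq\delta'$, the branch locus $\{\delta,\delta'\}$ is therefore stable under negation. ∎

Suppose $Q$ is a minimal right factor of $h$ of even degree $d\geq4$. The $Q$-blocks preserved by elements of $\tau N$ are $B$ and, if $m/d$ is even, one more block $B^*$. By Lemma 3.2, $N$ induces on $B\cup B^*$ a group containing $S\times S$. If $m/d$ is odd, references to $B^*$ below are to be ignored.

**Lemma 5.2.** *Let $Q$ be a quartic minimal right factor of $h$.*

*(a) Some element of $N''$ fixes $B$ pointwise and has nonconstant $\alpha$-signs on $B$.*

*(b) Some $\gamma\in\tau G_0$ has $0$ as its only fixed point on $\mathbb Z/m$, and has $\psi(\gamma)=1$.*

*(c) Some $\gamma\in\tau G_0$ fixes $0$, has $\psi(\gamma)=0$, and has $\alpha$-sign 1 at all its fixed points.*

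*Proof.* The group $N$ induces $S_4$ on each block.

(a) Consider the group induced by the stabilizer of $B$ in $G$ on the eight elements $\pm\sqrt{u_j-\alpha}$, $j\in B$. Suppose every element fixing $B$ pointwise has constant signs. Then this group is an extension of $S_4$ by a group of order 2. The preimage of the Klein group $V_4$ is $\langle\rho^2,\rho\iota\rangle$, which is dihedral of order 8. This is impossible, because that group has no automorphism of order 3.

So some $\xi\in G$ fixes $B$ pointwise and has nonconstant signs. Choose $\nu\in N'$ inducing a 3-cycle on $B$ that moves the sign vector of $\xi$. Then $[[\xi,\nu],\nu]\in N''$ has the required property.

(b) The element $\tau$ is a transposition on $B$ and a double transposition on $B^*$. So every element of $\tau\rho N'$ is even on $B$ and odd on $B^*$.

This coset contains an element $\gamma_1$ that fixes 0 and has $\psi(\gamma_1)=1$. This is clear if $\psi$ is nontrivial on $N'\cap H$. Otherwise $\psi$ descends with $M=N'$, and its extension takes the value 1 on $\rho$ by (5.1). Then any element of the coset that fixes 0 will do.

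The group $(N\cap H)'$ lies in $N'\cap\ker\psi$. It induces a group of order 3 on $B$, and its image on $B\cup B^*$ contains $1\times V_4$. Multiplying $\gamma_1$ by a suitable element of it, we obtain a 3-cycle on $B$ and a 4-cycle on $B^*$.

(c) If $\psi$ is nontrivial on $N'\cap H$, the construction in (b) also works with $\psi(\gamma)=0$. We then adjust the sign using $s$.

Otherwise, let $L$ be the pointwise stabilizer of $B$ in $N''$, so that $\psi(L)=0$. By (a) and the 2-transitivity of $N$ on $B$, half of the elements $\nu\in L$ have different $\alpha$-signs at $0$ and $m/2$. On $B^*$ the group $L$ induces $1$ or $V_4$. So $\tau\nu$ has a fixed point in $B^*$ for at most a quarter of the $\nu\in L$. Hence some $\tau\nu$ has exactly the fixed points $0$ and $m/2$, with equal $\alpha$-signs. Multiply by $s$ if necessary. ∎

**Proposition 5.3.** *Suppose $h$ has no adapted right factor.*

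*(I) Some $\gamma\in\tau G_0$ fixes $0$, has $\chi_\alpha(\gamma,0)=0$ and $\psi(\gamma)=1$, and has $\alpha$-sign 1 at every other fixed point.*

*(II) If $h$ has no quadratic right factor, then $h(X^2+\alpha)$ is Kronecker conjugate to neither $h(X^2+\beta)$ nor $h(-X^2+\beta)$.*

*Proof.* For (II) we take $\tau=\iota$. Consider an element of $\iota\Pi_0$ that fixes $u_j$. It fixes the roots of $h(X^2+\beta)$ over $u_j$ when its $\beta$-sign is 0, and those of $h(-X^2+\beta)$ when its $\beta$-sign is 1.

Assume that (I) or (II) fails. Let $K$ be the subgroup of $G_0$ fixing all $u_j$. On $K$ define the linear forms
$$\lambda_j=\chi_\alpha(\cdot,j),\qquad\mu_j=\chi_\alpha(\cdot,j)+\chi_\beta(\cdot,j).$$

*Suppose $m$ is odd.* Elements of $\tau K$ fix only 0. If $\mu_0\ne0$, all four pairs of $\alpha$- and $\beta$-signs occur there, and both assertions hold. So all $\mu_j$ vanish. In particular $m>1$.

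*Suppose $m$ is even.* If (I) fails, then $\mu_0$ vanishes on the kernel of $\lambda_0+\lambda_{m/2}$. So
$$\mu_0\in\{0,\ \lambda_0+\lambda_{m/2}\}.\tag{5.2}$$
Conjugating by $\sigma^{m/2}$ gives $\mu_0=\mu_{m/2}$. If (II) fails, then an element of $\tau K$ has equal $\alpha$-signs exactly when it has equal $\beta$-signs. This again gives $\mu_0=\mu_{m/2}$.

Suppose $h$ has a quadratic right factor, so that it is (I) that fails. Translate so that $h$ is even. By (5.2), one of $(u_0\mp\alpha)(u_0-\beta)$ is a square in $\bar k(u_0,\dots,u_{m-1})$. Lemma 5.1 gives $\beta=-\alpha$. Then $U^2$ is adapted, a contradiction.

So $h$ has no quadratic right factor. The relation $\mu_j=\mu_{j'}$ is invariant and nontrivial. Hence there is a minimal right factor $Q$, of degree $d\geq3$, such that $\mu_j$ depends only on the $Q$-block of $j$.

If $d$ is odd, then $\psi$ descends by Lemma 3.3(a). Its extension vanishes on $\rho$, because $\rho^d=s$. This contradicts (5.1). If $d=4$, then Lemma 5.2(b) and (c), together with multiplication by $s$, prove (I) and (II).

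It remains to treat nonsolvable $Q$ of even degree. Let $i\in\mathbb F_2$. We construct a $\gamma\in\tau G_0$ that fixes 0, has $\psi(\gamma)=i$, and has arbitrarily prescribed $\alpha$-signs at its fixed points. This proves (I) and (II).

By (5.1), $\psi$ is nontrivial on $N\cap H$. Its kernel there has index 2, so it is still transitive on $B\setminus\{0\}$, which has odd size. Thus the elements of $\tau(N\cap H)$ with $\psi=i$ have on average one fixed point in $B\setminus\{0\}$. Choose one, $\gamma$, with at most one.

The derived subgroup of the pointwise stabilizer of $B$ in $N$ fixes all the square roots over $B$, and it induces at least $S$ on $B^*$. By (F5) we can use it to make $\gamma$ a derangement on $B^*$. The fixed set of $\gamma$ is now $\{0\}$ or $\{0,j\}$ with $j\in B$.

By Lemma 3.3(b), the $\alpha$-signs of $K$ are not all constant on $B$. Since $N^\infty$ is perfect and transitive on $B$, the same holds for $[K,N^\infty]$. The form $\mu_0$ vanishes on $[K,N^\infty]$. By 2-transitivity, this group contains an element with different $\alpha$-signs at $0$ and $j$. Together with $s$, it lets us prescribe both signs. ∎

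**Corollary 5.4.** *Let $f=h_0(D_e(X,A))$ be monic, with $A\neq0$ and $4\mid e$, and let $e$ be maximal for this $A$. Write $\tau=\tau_a$, and write $f=f_1(D_{e/2}(X,A))$. Then some $\gamma\in\tau\Pi_0$ has the following two properties.*

* *It acts on the $D_e$-block of $x_0$, identified with $\mathbb Z/e$, by $i\mapsto-ai$.*
* *It fixes only the two roots of $f_1$ that lie under this block.*

*Proof.* We have $f_1(Y)=h_0(Y^2-2A^{e/2})$. Apply Proposition 5.3(I) to $h_0$, with $\alpha=-2A^{e/2}$ and $\beta=2A^{e/2}$. There is no adapted right factor, by the maximality of $e$. The resulting $\gamma$ has the second property.

The roots in the block are $\zeta_e^iz+A/(\zeta_e^iz)$. Since $\psi(\gamma)=1$, the element $\gamma$ negates $z^e-(A/z)^e$. So $\gamma z=\zeta_e^bA/z$ for some $b$, and $\gamma$ acts on the block by $i\mapsto-ai-b$.

As $\gamma$ fixes $z^{e/2}+(A/z)^{e/2}$, the integer $b$ is even. Multiply $\gamma$ on the left by $\sigma^{b\deg h_0}$, which acts trivially on the roots of $f_1$. ∎

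## 6. Proof of Theorem B

Put $(c,e)=(-1,4)$ in case (1), and $(c,e)=(2,8)$ in case (2). Let $n=\deg f$. Let $s=\sigma^{n/2}$, which negates all roots of $f$. The roots of $f(\sqrt c\,X)$ are the $x_j/\sqrt c$. So the hypothesis says:

**(T)** If $\gamma\in\Pi$ negates $\sqrt c$, then $\gamma$ fixes a root of $f$ exactly when $\gamma s$ does.

Applying (T) to $\iota$ in case (1), or to $\tau_a$ with $a_2=5$ in case (2), shows that $e\mid n$. We prove by induction on $n$ that $f$ has a right factor $D_e(X,A)$, with $A=0$ in case (1).

**Step 1: the case where $f$ has a minimal right factor $P$ of odd degree $d$.**

Write $f=f_1\circ P$ with $f_1$ centred of degree $n_1$. The central element $s$ acts on the roots of $f_1$ as translation by $n_1/2$, so $f_1$ is even. Property (T) passes to $f_1$, as in Lemma 2.1. By induction $f_1=h_0(D_e(X,A))$, with $A=0$ in case (1).

Let $K$ be the kernel of $f=f_1\circ P$. Let $V$ be its Sylow $d$-subgroup if $P$ is solvable, and let $V=K^\infty$ otherwise. We claim that $\sigma^{n/e}$ centralizes $V$.

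Certainly $\sigma^{n/2}$ does. Suppose $\sigma^{n/l}$ does, where $l\in\{2,4\}$ and $l<e$. We show that $\sigma^{n/2l}$ does. Let $\tau=\tau_a$, with $a_2=-1$ in case (1) and $a_2=1+l$ in case (2). If $P$ is solvable, take also $a_d=1$. Then $\tau$ negates $\sqrt c$.

The $P$-blocks preserved by $\tau$ form a subgroup $E\le\mathbb Z/n_1$. Its order is $l$ times a power of $d$ if $P$ is solvable, and is $l$ otherwise. The blocks preserved by $\tau s$ form the coset $E'=E+n_1/2l$.

*Let $P$ be solvable.* Then $\tau$ fixes all roots over $E$, and $\tau s$ fixes all roots over $E'$. The phase functions of $V$ have period $n_1/l$. Suppose they do not all have period $n_1/2l$. Those that change sign under translation by $n_1/2l$ then restrict to a nonzero translation-invariant space on $E\cup E'$. This space has a nonzero vector fixed by the $d$-part of $E$. So it contains the function equal to $1$ on $E$ and $-1$ on $E'$. Subtracting the constant 1, we get a $\kappa\in V$ such that $\tau\kappa$ has a fixed point and $\tau\kappa s$ has none. This contradicts (T).

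*Let $P$ be nonsolvable.* Suppose the blocks $0$ and $n_1/2l$ are not linked. By Lemma 3.2(a) and (F5), some $\kappa\in V$ is trivial on the first and makes $\tau\kappa s$ a derangement on the second. The element $\sigma^{n/l}$ commutes with $\tau\kappa s$ and permutes $E'$ transitively. So $\tau\kappa s$ has no fixed point at all, while $\tau\kappa$ fixes $x_0$. This contradicts (T). Hence the two blocks are linked, and Lemma 3.2(b) shows that $\sigma^{n/2l}$ centralizes $V$.

This proves the claim. Let $C$ be the centralizer of $V$ in the subgroup of $G_0$ that fixes all roots of $h_0$. Then $C/(C\cap K)$ is a 2-group, and $C\cap K$ is $V$ in the solvable case and trivial otherwise. So $C$ has a unique Sylow 2-subgroup. This subgroup is normal in $G_0$ and contains $\sigma^{n/e}$. Its orbits lie in blocks of size $ed$, so they have size $e$. Thus $f$ has a right factor $R$ of degree $e$.

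The polynomial $P$ maps an $R$-block bijectively onto a $D_e$-block of $f_1$. The stabilizer of the first block has odd index $d$ in that of the second. Since $\operatorname{Mon}(D_e(X,A))$ is a 2-group, it equals $\operatorname{Mon}(R)$. By (F1), $R$ has the required form.

*From now on, $f$ has no right factor of odd degree greater than 1.*

**Step 2: a criterion for a quadratic factor.**

*Let $f=h(X^l)$ with $l\in\{2,4\}$ and $m=\deg h$ even. View the kernel $K$ as a group of phase functions $\mathbb Z/m\to\mathbb Z/l$. Suppose $\varphi(0)=\varphi(m/2)$ for every $\varphi$ in $K[2]=\{\varphi\in K:2\varphi=0\}$. Then $h$ has a quadratic right factor.*

The group $K[2]$ does not separate points, so it is constant on the blocks of a minimal right factor $Q$ of $h$. Suppose $d=\deg Q>2$.

The group $N$ acts trivially on $K[2]$ and on $K/K[2]\cong2K$. So its elements of odd order act trivially on $K$. They generate a group that is transitive on each $Q$-block. Hence $K$ is constant on $Q$-blocks. Each possibility for $Q$ now leads to a contradiction.

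* If $d$ is odd, Lemma 3.3(a) gives a normal subgroup whose orbits on the roots of $f$ have size $d$. So $f$ has a right factor of odd degree.
* If $Q$ is nonsolvable of even degree, we contradict Lemma 3.3(b), applied to $h(X^2)$.
* If $d=4$ and $l=2$, Lemma 5.2(b) gives an element that negates $\sqrt c$ and fixes exactly one $u_j$. This violates (T).
* If $d=4$ and $l=4$, Lemma 5.2(a) gives a $\nu\in N''$ that fixes $B$ pointwise and whose phases on $B$ are nonconstant modulo 2. The group $N''$ acts on every $Q$-block through $V_4$, so $\nu^2\in K$. But $\nu^2$ is not constant on $B$.

**Step 3: the right factor of degree 4.**

Write $f=h(X^2)$ and $m=\deg h$. Let $\tau=\iota$ in case (1), and $\tau=\tau_a$ with $a_2=3$ in case (2). By (T), every element of $\tau K$ has different signs at its two fixed points $0$ and $m/2$. So Step 2 applies, and $f$ has a right factor $(X^2+\alpha)^2$.

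Suppose $\alpha\ne0$. This factor is $D_4(X,A)+\text{const}$ with $A=-\alpha/2$. Let $D_{e'}(X,A)$ be a right factor with $4\mid e'$ and $e'$ maximal, and take $\gamma$ from Corollary 5.4.

The element $\gamma$ fixes $x_0$. Since $s$ acts trivially on the roots of the polynomial $f_1$ of that corollary, $\gamma s$ can have fixed points only in the block of $x_0$. By (T), the congruence
$$(a+1)\,i\equiv e'/2\pmod{e'}$$
is solvable. In case (1), $a=-1$, so this is impossible. In case (2), $a_2=3$, so $8\mid e'$, and $D_8(X,A)$ is a right factor of $f$.

This finishes case (1). In case (2) it remains to treat $\alpha=0$.

**Step 4: case (2) with $f=h(X^4)$.**

Now $m=\deg h$ is even, and $K$ consists of functions $\mathbb Z/m\to\mathbb Z/4$. Let $\tau=\tau_a$ with $a_2=5$. Its fixed set on $\mathbb Z/m$ is $E=\{j:4j=0\}$. Its phase is 0 at $0$, is 2 at $m/2$, and is odd at $\pm m/4$ if $4\mid m$. Multiplication by $s$ adds 2 to all phases. So (T) gives:
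$$\text{if $\varphi\in K$ takes only even values on $E$, then $\varphi(0)=\varphi(m/2)$.}\tag{6.1}$$
By Step 2, $f$ has a right factor $(X^4+\alpha)^2$. If $\alpha=0$, this is $D_8(X,0)$ and we are done. Suppose $\alpha\ne0$.

Let $\Phi$ be the group of those $\varphi\in K$ with $\varphi(j+m/2)=-\varphi(j)$ for all $j$. It is translation-invariant.

The element $\rho=\sigma^{m/2}$ is central in $\operatorname{Mon}(h)$. It multiplies every fourth root of every $u_ju_{j+m/2}$ by $\zeta_4$, and so do its conjugates in $G_0$. Hence $[\rho,\gamma]\in\Phi$ for all $\gamma\in G_0$. On the other hand, $\rho$ is not central in $\operatorname{Mon}(h(X^2))$, because it induces a 4-cycle in the dihedral group $\operatorname{Mon}((X^2+\alpha)^2)$. So some element of $\Phi$ takes an odd value.

It follows that some $\varphi\in\Phi$ takes only odd values on $E$. This is clear if $4\nmid m$. If $4\mid m$, the pairs $(\varphi(0),\varphi(m/4))$ modulo 2 form a nonzero subspace of $\mathbb F_2^2$ that is stable under exchanging the coordinates, so it contains $(1,1)$.

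The function $\varphi-\varphi(0)\in K$ then takes even values on $E$. It is 0 at $0$ and 2 at $m/2$. This contradicts (6.1). ∎

## 7. Proof of Theorem A

We use induction on $n=\deg f$, the case $n=1$ being trivial.

Let $P$ be a minimal right factor of $f$. By Lemma 2.1, we have $f=h\circ P$ and $g=\tilde h\circ\tilde P$, where $\tilde P$ is minimal and $h,\tilde h$ are monic, centred and Kronecker conjugate. By induction, $\tilde h(X)=h(\pm X)$. Put $m=\deg h$, and let $K$ be the common kernel of the two decompositions.

**Case 1: $P$ can be chosen cyclic or dihedral of odd degree.**

Replacing $g(X)$ by $g(-X)$ if necessary, we may take $\tilde h=h$ with $\tilde P$ monic. Apply Proposition 4.1.

**Case 2: Case 1 does not apply, and $P$ can be chosen quadratic.**

Then $f=h(X^2+\alpha)$ and $g=h(\pm X^2+\beta)$. It suffices to show that $g(X)$ is $f(X)$ or $f(\sqrt{-1}\,X)$. In the latter case Theorem B(1) gives $f\in k[X^4]$, and so $g=f$. We may therefore assume $\alpha\ne\beta$.

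*Suppose $h$ has no quadratic right factor.* An adapted right factor of $h$ would have odd degree $d$. It would give $f$ a right factor $D_{2d}(X,A)$, putting us in Case 1. So there is none, and Proposition 5.3(II) gives a contradiction.

*Suppose $h$ is even.* Then we may take $g=h(X^2+\beta)$, and by symmetry we may assume $\alpha\neq0$. So $f$ has the right factor $D_4(X,A)$ with $A=-\alpha/2$. Apply Corollary 5.4 with $\tau=\iota$.

We obtain an element $\gamma$ whose fixed set on $\mathbb Z/m$ is the subgroup $E$ of order $e/2$, and whose $\alpha$-signs all vanish. Then $\gamma\sigma^m$ fixes no root of $f$, so the $\beta$-signs of $\gamma$ vanish too.

Kronecker conjugacy on $\gamma K$ now shows that the form $\chi_\beta(\cdot,0)$ on $K$ vanishes wherever all the forms $\chi_\alpha(\cdot,j)$, $j\in E$, vanish. So it is a linear combination of them.

If $e>4$, these forms are all equal, since the kernel of the dihedral group of degree $e$ acting on $\mathbb Z/(e/2)$ has order 2. If $e=4$, then $E=\{0,m/2\}$. All the forms take the value 1 on $\sigma^m$. In both cases, therefore, $\chi_\beta(\cdot,0)$ equals $\chi_\alpha(\cdot,0)$ or $\chi_\alpha(\cdot,m/2)$.

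So one of $(u_0\mp\alpha)(u_0-\beta)$ is a square in $\bar k(u_0,\dots,u_{m-1})$. Lemma 5.1 gives $\beta=\pm\alpha$. Hence $g(X)$ is $f(X)$ or $f(\sqrt{-1}\,X)$.

**Case 3: every minimal right factor of $f$ is quartic or nonsolvable.**

By (F2), $P$ is the only minimal right factor. We claim that $K$ has the same kernel on some $P$-block and some $\tilde P$-block.

If $P$ is nonsolvable, then so is $\tilde P$. Each simple factor of $K^\infty$ acts nontrivially on a block of each kind, so the claim follows from (F5).

Let $P$ and $\tilde P$ be quartic. Let $\mathcal D$ be the set of $\kappa\in K$ such that $\iota\kappa$ fixes no root of $f$. The polynomial $g$ gives the same set. Let $M$ be the kernel of $K$ on the union of the $P$-blocks that $\iota$ preserves. These are block $0$ and, if $m$ is even, block $m/2$. Then $\mathcal DM=\mathcal D$.

By Lemma 3.2, the largest normal 2-subgroup $O$ of $K/M$ is $V_4$ if $m$ is odd, and $V_4\times V_4$ if $m$ is even. The element $\iota$ is a transposition on block 0 and a double transposition on block $m/2$. So $(\mathcal D/M)\cap O$ has two elements if $m$ is odd. If $m$ is even, it is the product of a 2-element set and a 3-element set.

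Every nontrivial normal subgroup of $K/M$ meets $O$ in a subgroup of order divisible by 4. Hence $M$ is the largest normal subgroup of $K$ that stabilizes $\mathcal D$ under multiplication. It is therefore the same for $f$ and $g$. This proves the claim for odd $m$.

For even $m$, the stabilizer in $O$ of $(\mathcal D/M)\cap O$ has order 2, and its normal closure is $V_4\times1$. So this subgroup is also the same for $f$ and $g$. Thus the kernel $L$ of $K/M$ on the $\tilde P$-block $m/2$ meets $O$ in $V_4\times1$.

Then $L$ centralizes $1\times V_4$, so it induces $1$ or $V_4$ on the $P$-block $m/2$. Hence the action on the $P$-block 0 embeds $L/(V_4\times1)$ in $S_4/V_4\cong S_3$. No subgroup of $S_3$ maps onto $V_4$, so $L$ is trivial on the $P$-block $m/2$. The two kernels have the same index, and the claim follows.

By the claim and (F4), some roots $x_i$ of $f$ and $y_j$ of $g$ have the same stabilizer in $K$. Since $P$ is the only minimal right factor, Lemma 3.2(b) shows that distinct roots of $f$ have distinct stabilizers in $K$.

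An element of $G$ that fixes $y_j$ normalizes the stabilizer of $y_j$ in $K$, so it fixes $x_i$. Hence $x_i\in k(y_j)$, and $g=f\circ\lambda$ for a linear $\lambda\in k[X]$. As $f$ and $g$ are monic and centred, $\lambda=\pm X$.

This proves Theorem A, and with it Theorem 1. ∎
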